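\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Span}{\operatorname{Span}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\bff}{\mathbf f}
\newcommand{\br}{\mathbf r}
\newcommand{\im}{\mathrm i}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

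\title{On the generic orbital instability of vortices of the NLS in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a generic nonlinearity, all vortices of a given frequency of the translation invariant nonlinear Schr\"odinger equation in the plane are orbitally unstable, even the spectrally stable ones. With a radial potential, a nondegenerate vortex is generically stable exactly when it is a local minimizer of the energy at fixed mass. The proof uses invariant measures in place of dispersive estimates, and it shows that the required nonlinear Fermi golden rule is generic.
\end{abstract}

\section{Introduction}

The subject of this paper is the nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
\im u_t=-\Delta u+Vu+\beta(|u|^2)u,\qquad (t,x)\in\R\times\R^2 .
\end{equation}
The potential $V$ is real, smooth and exponentially decreasing, and it may be zero. We fix any $p_0\ge2$ and take $\beta$ in the Fr\'echet space
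\[
\cB=\Big\{\beta\in C^\infty([0,\infty),\R):\ \beta(0)=0,\ \sup_{s}(1+s)^{-p_0}|\beta^{(k)}(s)|<\infty\text{ for all }k\Big\}.
\]
A bound state is a solution $e^{\im\omega t}\phi(x)$ with $\omega>0$ and $0\neq\phi\in H^1$. It is smooth and decays exponentially with all its derivatives. For radial $V$, a \emph{vortex} is a bound state which in polar coordinates reads
\[
\phi=e^{\im m\theta}\psi(r),\qquad m\ge1,\quad \psi\text{ real valued}.
\]
The profile $\psi$ may change sign. The conserved energy and mass are
\[
E(u)=\frac12\int|\nabla u|^2+V|u|^2+B(|u|^2)\,dx,\qquad Q(u)=\frac12\int|u|^2dx,
\]
where $B(s)=\int_0^s\beta$. Let $d(u)$ be the $H^1$ distance from $u$ to the orbit of $\phi$ under phase rotations and, when $V=0$, translations.

\begin{definition}[Orbital stability]
We call $\phi$ \emph{orbitally stable} if for each $\epsilon>0$ there is $\delta>0$ such that the solutions with $d(u(0))<\delta$ exist and satisfy $d(u(t))<\epsilon$ for all $t\ge0$.
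\end{definition}

\begin{definition}
As in \cite{CM}, $\phi$ is \emph{trapped by the energy} if it is a local minimizer of $E$ on $\{u\in H^1:Q(u)=Q(\phi)\}$.
\end{definition}

Two cases are classical. A trapped bound state is stable if it is nondegenerate in the sense of (H3) below \cite{GSS}. An eigenvalue of the linearization $\cL$ with positive real part causes instability \cite{M1,GO}, and this is how the instability of vortices is obtained in \cite{M2}. Neither case covers the cubic quintic equation
\begin{equation}\label{CQ}
\im u_t=-\Delta u-(|u|^2-|u|^4)u ,
\end{equation}
for which Pego and Warchall \cite{PW} found numerically whole intervals of spectrally stable vortices.

Cuccagna \cite{Cu} proposed that spectrally stable excited states are destroyed by the radiation emitted by modes of negative energy; see also \cite{CM0,KPS}. The mechanism is the nonlinear Fermi golden rule (FGR) of \cite{Si,BP,SW}. The closest result to ours is due to Cuccagna and Maeda \cite{CM}. They prove that a bound state which is not trapped is unstable if it is conditionally asymptotically stable. They obtain the latter property for $V\ne0$, assuming that $\cL$ has no embedded eigenvalues or threshold resonances, that its eigenvalues are nonresonant, and that the FGR holds for all minimal combinations of internal modes.

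That paper leaves open the translation invariant case, the existence of a mode of negative energy (inferred there from \cite{PW}), and the genericity of the hypotheses. Genericity of the FGR is conjectured in \cite{GS} and is described in the survey \cite{CM2} as unproved outside special situations. Results for small solutions or nearly integrable equations are in \cite{BC,Ri}. On embedded eigenvalues see \cite{CPV}, where the linear operator is perturbed rather than the equation, and the recent \cite{Ki}.

Our main result has no spectral, nondegeneracy or FGR hypothesis.

\begin{theorem}\label{th:main}
Let $V=0$ and $\omega_0>0$. There is a residual set of $\beta\in\cB$ for which the following hold.
\begin{itemize}
\item[(1)] Every vortex of frequency $\omega_0$ is orbitally unstable, whatever its winding number and its number of nodes.
\item[(2)] For every $H^1$ continuous family of vortices $\phi_\omega$, with $\omega$ in an open interval $\mathcal O$, the vortex $\phi_\omega$ is orbitally unstable for $\omega$ in an open dense subset of $\mathcal O$.
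\end{itemize}
\end{theorem}

With a potential we obtain a generic converse of the energy criterion. It is a version, for planar vortices, of the conjecture in \cite{Cu}.

\begin{theorem}\label{th:iff}
Let $V$ be radial, possibly zero, and let $\phi$ be a nondegenerate vortex for $\beta_0\in\cB$. Let $\phi_\beta$ be its continuation, at fixed frequency, to a small neighborhood $\cU$ of $\beta_0$. For $\beta$ in an open dense subset of $\cU$, the vortex $\phi_\beta$ is orbitally stable if and only if it is trapped by the energy.
\end{theorem}

Both theorems rest on a criterion for a single equation and an arbitrary bound state.

\begin{theorem}\label{th:crit}
Assume (H1)--(H6) of Section \ref{sec:hyp}. Then $\phi$ is orbitally stable if and only if it is trapped by the energy.
\end{theorem}

\begin{remark}
Unlike \cite{CM}, Theorem \ref{th:crit} allows $V=0$ and embedded eigenvalues, and it does not pass through conditional asymptotic stability. Its FGR concerns only pure harmonics of the eigenvalues that carry nonpositive energy, and any one harmonic suffices. We do require that certain sums of eigenvalues avoid the threshold, a generic condition not listed in \cite{CM}.
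\end{remark}

\begin{remark}
Theorem \ref{th:main} applies to arbitrarily small perturbations of \eqref{CQ}. For \eqref{CQ} itself our result remains conditional on (H3)--(H6). We prove no scattering and no bound on the time of instability.
\end{remark}

For $V=0$ no numerical input is needed to see that vortices are not trapped. The proof adapts a Perron--Frobenius argument familiar for Ginzburg--Landau vortices \cite{Mi}. Set $S=E+\omega Q$ and $\cH=\nabla^2S(\phi)$.

\begin{proposition}\label{prop:notrap}
If $V=0$, no vortex is trapped by the energy.
\end{proposition}

\begin{proof}
For $v=e^{\im m\theta}(a(r)\cos\theta+\im b(r)\sin\theta)$ with $a,b$ real, $\langle\cH v,v\rangle$ equals
\[
\pi\!\int_0^\infty\!\Big[a'^2+b'^2+\Big(\frac{m^2+1}{r^2}+\omega+\beta(\psi^2)\Big)(a^2+b^2)+2\psi^2\beta'(\psi^2)a^2+\frac{4m}{r^2}ab\Big]r\,dr .
\]
The pair $(a,b)=(\psi',-m\psi/r)$ gives $v=\partial_1\phi\in\ker\cH$. Take instead $(a,b)=(|\psi'|,-m|\psi|/r)$. Then $v=\pm\partial_1\phi$ near the origin, so $v\in H^1$. Only the last term of the integral changes, and therefore
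\[
\langle\cH v,v\rangle=-4\pi m^2\int_0^\infty(|\psi\psi'|-\psi\psi')\,r^{-2}dr<0 ,
\]
because $\psi^2$ decreases somewhere. Moreover $v\perp\phi$. Hence $u_t=(1-t^2Q(v)/Q(\phi))^{1/2}\phi+tv$ has the mass of $\phi$, and $E(u_t)-E(\phi)=\frac{t^2}2\langle\cH v,v\rangle+o(t^2)<0$ for small $t\ne0$.
\end{proof}

We describe the two main ideas informally. A solution that stays near $\phi$ forever produces an invariant probability measure, that is, a stationary random solution. Consider the model equation $\im\dot h=-\Delta h+|z|^2z\overline G$ of \cite{CM}, where $z$ oscillates with frequency close to $1$. If $h$ is stationary with values in $L^2$, each of its spectral components in time is an $L^2$ solution of a Helmholtz equation. This forces $z=0$ unless $\widehat G$ vanishes on the unit circle. To make this work for \eqref{NLS} one needs only the expectation of a virial identity, and translations then cause little trouble.

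For genericity we modify $\beta$ at very small densities. This acts on the tail of the vortex and near its zeros. The zeros contribute a power series, the tail contributes Bessel asymptotics, and the two cannot cancel.

Several ingredients come from earlier work. Lemma \ref{lem:profile} is a variant of the refined profile of \cite{CM3}. Virial identities are combined with the FGR in \cite{KMM} and averaged in time in \cite{Ta}. The time spectrum of limiting trajectories is exploited in \cite{KK}.

Section \ref{sec:hyp} lists the hypotheses and two propositions more precise than Theorems \ref{th:crit} and \ref{th:iff}. The first is proved in Sections \ref{sec:spec}--\ref{sec:escape} and the second in Section \ref{sec:gen}. Section \ref{sec:appl} contains the proof of Theorem \ref{th:main} and an unconditional example of a spectrally stable, orbitally unstable vortex.

\section{Hypotheses and statements}\label{sec:hyp}

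Throughout we assume the following.
\begin{itemize}
\item[(H1)] $\beta\in\cB$.
\item[(H2)] $V$ is real and smooth, and $|\partial^\alpha V|\le C_\alpha e^{-a|x|}$ for some $a>0$ and all $\alpha$.
\end{itemize}
Then \eqref{NLS} is locally well posed in $H^1$, with uniqueness in $L^\infty_tH^1$ \cite[Ch.~4]{Ca}.

We regard $L^2(\R^2,\C)$ as a real space with $\langle f,g\rangle=\Re\int f\bar g$. Put $J=-\im$, $\Omega(f,g)=\langle J^{-1}f,g\rangle$, $\cL=J\cH$ and $n(u)=\beta(|u|^2)u$. The complexification is identified with $L^2(\R^2,\C^2)$ through $v\mapsto(\bar v,v)$, and $(\cdot,\cdot)$ is the Hermitian extension of $\langle\cdot,\cdot\rangle$. In this frame $J=\im\sigma_3$, with $\sigma_3=\operatorname{diag}(1,-1)$, and $\cH=-\Delta+\omega+\mathcal V$, with $\mathcal V$ an exponentially decreasing Hermitian matrix. Thus $\cL\xi=\im\tau\xi$ means $\cH\xi=\tau\sigma_3\xi$. We write $\cS$ for the Schwartz class.

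The symmetries are generated by $T_a=JD_a$. Here $D_0=1$ and, only when $V=0$, $D_a=-\im\partial_a$ for $a=1,2$. We call $\phi$ \emph{nondegenerate} if the next condition holds.
\begin{itemize}
\item[(H3)] $\ker\cH=\Span\{T_a\phi\}$, and $\langle\eta_0,\phi\rangle\ne0$ for a solution $\eta_0$ of $\cH\eta_0=\phi$.
\end{itemize}
The second part is the usual condition $\frac d{d\omega}Q(\phi_\omega)\neq0$. For $V=0$ set $\eta_a=\im x_a\phi/2$, $a=1,2$. Then $\cH\eta_a=D_a\phi$ for all $a$. The matrix $\langle\cH\eta_a,\eta_b\rangle$ is diagonal, with entries $\langle\eta_0,\phi\rangle$ and $\|\phi\|^2_{L^2}/4$. So the generalized kernel of $\cL$ is $\Span\{T_a\phi,\eta_a\}$.
\begin{itemize}
\item[(H4)] The equations $\cL\xi=\pm\im\omega\xi$ have no nonzero bounded solution.
\item[(H5)] The span $L^2_d$ of all generalized eigenvectors of $\cL$ has finite dimension, $\Omega$ is nondegenerate on it, and the nonzero imaginary eigenvalues are semisimple.
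\end{itemize}
Let $\Lambda=\{\tau\in\R:\im\tau\text{ is an eigenvalue of }\cL\}$. This set is symmetric and contains $0$. Let $\Lambda_-$ consist of the $\lambda\in\Lambda\cap(0,\infty)$ such that $(\cH\cdot,\cdot)$ is not positive definite on $\ker(\cL-\im\lambda)$.

Extend the Taylor series of $\nabla S$ at $\phi$ by complex multilinearity, and define $G_k$ by the formal identity
\[
\nabla S\Big(\phi+\sum_{k\ge1}\zeta^k\xi_k\Big)=\sum_{k\ge1}\zeta^k\big(\cH\xi_k+G_k(\xi_1,\dots,\xi_{k-1})\big).
\]

\begin{definition}
An eigenvector $\xi_1\in\ker(\cL-\im\lambda)$ \emph{radiates by order $N$} if there are no $\xi_2,\dots,\xi_N\in\cS$ with
\begin{equation}\label{harm}
(\cH-k\lambda\sigma_3)\xi_k+G_k(\xi_1,\dots,\xi_{k-1})=0,\qquad 2\le k\le N .
\end{equation}
\end{definition}

The last hypothesis is imposed only if $\phi$ is spectrally stable, that is, if $\sigma(\cL)\subset\im\R$.
\begin{itemize}
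\item[(H6)] For each $\lambda\in\Lambda_-$ there is $N_\lambda\ge2$ such that:
\begin{itemize}
\item[(a)] $\omega$ is not a sum of $N_\lambda$ elements of $\Lambda$, and $N_\lambda\lambda$ is such a sum only as $\lambda+\dots+\lambda$;
\item[(b)] every nonzero vector in $\ker(\cL-\im\lambda)$ radiates by order $N_\lambda$.
\end{itemize}
\end{itemize}
Fix $M>0$ with $\frac12\langle\eta_0,\phi\rangle+M\langle\eta_0,\phi\rangle^2>0$, and consider the conserved quantity
\[
\cK(u)=S(u)-S(\phi)+M\big(Q(u)-Q(\phi)\big)^2 .
\]

\begin{proposition}\label{prop:escape}
Assume (H1)--(H6) and $\sigma(\cL)\subset\im\R$. There is $\epsilon_0>0$ such that no solution with $\cK(u)<0$ satisfies $d(u(t))\le\epsilon_0$ for all $t\ge0$.
\end{proposition}

\begin{proposition}\label{prop:gen}
In the setting of Theorem \ref{th:iff}, the vortex $\phi_\beta$ satisfies (H3)--(H6) for all $\beta$ in an open dense subset of $\cU$.
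\end{proposition}

Theorem \ref{th:iff} is immediate from Theorem \ref{th:crit} and Proposition \ref{prop:gen}.

\section{Spectral coordinates associated to $\cL$}\label{sec:spec}

In Sections \ref{sec:spec}--\ref{sec:escape} we assume (H1)--(H6). Write $\|\cdot\|$ for the $L^2$ norm, and set
\[
\|g\|_w=\|\langle x\rangle^{-2}g\|,\qquad \|g\|_X^2=\|\nabla g\|^2+\|g\|_w^2 .
\]
Let $L^2_w$ and $X$ be the corresponding Hilbert spaces. By Hardy's inequality $\|\langle x\rangle^{-3/2}g\|\lesssim\|g\|_X$, so $X$ embeds compactly in $L^2_w$.

\begin{lemma}\label{lem:reg}
Let $g\in X$, $\tau\in\C$ and $(\cL-\im\tau)g\in\cS$. If $\tau\ne\pm\omega$, then $g\in\cS$. If $\tau=\pm\omega$, then $g$ is bounded.
\end{lemma}

\begin{proof}
By local elliptic regularity $\mathcal Vg\in\cS$. So each component $g_i$ solves $(-\Delta+\omega\mp\tau)g_i=h\in\cS$. If the symbol has no zero, then $g_i\in\cS$. If it vanishes on a circle, then $\hat h$ vanishes there, since $\hat g_i$ is square integrable near the circle. Again $g_i\in\cS$. If $-\Delta g_i=h$, then $\nabla g_i\in L^2$ forces $\int h=0$, and $g_i$ is a constant plus the Newtonian potential of $h$, which is bounded.
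\end{proof}

In particular $L^2_d\subset\cS$. Let $P_d$ be the $\Omega$-orthogonal projection onto $L^2_d$. It commutes with $\cL$ and is given by pairings with Schwartz functions. Let $H^1_c$ and $\cS_c$ be its kernels in $H^1$ and $\cS$.

\begin{lemma}\label{lem:coer}
We have $\langle\cH g,g\rangle\gtrsim\|g\|_{H^1}^2$ on $H^1_c$.
\end{lemma}

\begin{proof}
The spaces $H^1_c$ and $L^2_d\supset\ker\cH$ are orthogonal for the form $(\cH\cdot,\cdot)$, which is coercive up to a compact term. So this form is nondegenerate on $H^1_c$ and makes it a Pontryagin space, with some finite negative index $k$. For large $a>0$, the operator $(\cL+a)(\cL-a)^{-1}$ is an isomorphism of $H^1_c$ preserving the form. By the Pontryagin--Iohvidov theorem \cite[Ch.~IX]{Bo}, such an operator has an invariant nonpositive subspace of dimension $k$. If $k>0$, this yields an eigenvector of $\cL$ in $H^1_c$, contrary to the definition of $L^2_d$.
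\end{proof}

Let $Z$ be the real space whose complexification is spanned by the $\eta_a$ and the generalized eigenvectors of the nonzero eigenvalues. For $z\in Z$ we have $\cL z=Az+c_1(z)\cdot T\phi$, with $A:Z\to Z$ and $c_1$ linear.

For the rest of this section suppose that $\sigma(\cL)\subset\im\R$ and $\Lambda_-\ne\emptyset$. Then $z=\sum_{\tau\in\Lambda}z_\tau$ with $Az_\tau=\im\tau z_\tau$. Let $N=\max N_\lambda$, and let $\mathcal T$ be the set of sums of $N$ elements of $\Lambda$. By (H6), $\pm\omega\notin\mathcal T$. A polynomial $\pi$ on $Z$ has \emph{frequency} $\tau$ if $\pi(e^{tA}z)=e^{\im\tau t}\pi(z)$.

\begin{lemma}\label{lem:profile}
There are real polynomial maps on $Z$, of degree at most $N$,
\[
\Phi=\phi+z+O(z^2)\in\cS,\qquad Y=Az+O(z^2)\in Z,\qquad c=O(z),\qquad F=\sum_{\tau\in\mathcal T}F^\tau ,
\]
such that, with $R(z)=O(|z|^{N+1})$ in $\cS$,
\begin{equation}\label{profile}
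J\nabla S(\Phi)=D\Phi\,Y+c\cdot T\Phi+F+R .
\end{equation}
Setting $|F(z)|^2=\sum_\tau\|F^\tau(z)\|^2$, they have the following properties.
\begin{itemize}
\item[(1)] $Y(e^{tA}z)=e^{tA}Y(z)$.
\item[(2)] $F^\tau$ has frequency $\tau$. It takes values in a finite dimensional space $E_\tau\subset\cS_c$ with $E_\tau\cap(\cL-\im\tau)\cS_c=\{0\}$.
\item[(3)] For each $C$, we have $|F(z)|\gtrsim|z|^N$ for small $z$ with $|z|\le C\max_{\lambda\in\Lambda_-}|z_\lambda|$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose algebraic complements $E_\tau$ of $(\cL-\im\tau)\cS_c$ in $\cS_c$, with $E_{-\tau}$ conjugate to $E_\tau$. Then $\cS$ is the sum of $(\cL-\im\tau)\cS$, the generalized eigenspace of $\im\tau$, and $E_\tau$. The part of \eqref{profile} of degree $k\ge2$ and frequency $\tau$ reads
\[
-(\cL-\im\tau)\Phi_k^\tau+(Y_k^\tau+c_k^\tau\cdot T\phi)+F_k^\tau=\text{terms fixed at lower degrees}.
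\]
We solve it coefficient by coefficient, with the middle term in the generalized eigenspace of $\im\tau$ and with $F^\tau_k\in E_\tau$. The choices for $\tau$ and $-\tau$ are made conjugate. After degree $N$ we shrink $E_\tau$ to the span of the vectors used. This gives \eqref{profile}, (1) and (2).

Let $\lambda\in\Lambda_-$ and $2\le k\le N_\lambda$. By (H6a), $k\lambda\notin\Lambda$, and a monomial of frequency $k\lambda$ and degree at most $k$ has degree $k$ and involves only $z_\lambda$. Hence
\begin{equation}\label{pure}
F^{k\lambda}(z)=F_k(z_\lambda)+O(|z|^{k+1}).
\end{equation}
For $\xi\in\ker(\cL-\im\lambda)$ we also get $Y_k(\xi)=0$ and $c(\xi)=0$. So the vectors $\xi_k=\Phi_k(\xi)$ satisfy $(\cL-\im k\lambda)\xi_k+JG_k=F_k(\xi)$. By (H6b), the homogeneous polynomials $F_2,\dots,F_{N_\lambda}$ have no common zero on the unit sphere of $\ker(\cL-\im\lambda)$. Thus $\|F_k(z_\lambda)\|\gtrsim|z_\lambda|^k$ for some $k\le N_\lambda$ depending on $z$. Now (3) follows from \eqref{pure}.
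\end{proof}

For small $\delta>0$ set $E^\delta(\tau)=E_{\tau_0}$ if $|\tau-\tau_0|\le\delta$ for some $\tau_0\in\mathcal T$, and $E^\delta(\tau)=\{0\}$ otherwise. The next inequality is the only resolvent estimate we use.

\begin{lemma}\label{lem:lin}
For every $\varsigma>0$ there are $\delta,C>0$ such that, for all $\tau\in\R$, $g\in H^1_c$ and $f\in E^\delta(\tau)$,
\[
\|g\|_w^2+\|f\|^2\le\varsigma\|\nabla g\|^2+C\|(\cL-\im\tau)g+f\|_w^2 .
\]
\end{lemma}

\begin{proof}
Otherwise there are $\tau_n$, $g_n$ and $f_n\in E^{1/n}(\tau_n)$ with
\[
\|g_n\|_w^2+\|f_n\|^2=1,\qquad \|\nabla g_n\|^2\le1/\varsigma,\qquad \|(\cL-\im\tau_n)g_n+f_n\|_w\to0 .
\]
Along a subsequence, $f_n\to f$ and $g_n\to g$ in $L^2_w$. Here $g\in X$, $P_dg=0$ and $(g,f)\ne0$.

If $|\tau_n|\to\infty$, then $f=0$, and dividing the equation by $\tau_n$ gives $g=0$. So we may assume $\tau_n\to\tau$. Then $(\cL-\im\tau)g+f=0$, with $f\in E_\tau$ if $\tau\in\mathcal T$ and $f=0$ otherwise. If $\tau=\pm\omega$, then $f=0$, and $g=0$ by Lemma \ref{lem:reg} and (H4). If $\tau\neq\pm\omega$, then $g\in\cS_c$, so $f=0$ by Lemma \ref{lem:profile}(2), and then $g\in L^2_d\cap\cS_c=\{0\}$. Each case is a contradiction.
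\end{proof}

\section{Modulation and equations}\label{sec:mod}

\begin{lemma}[Modulation]\label{lem:mod}
Let $\Phi=\phi+z+O(z^2)$ be a polynomial map from $Z$ to $\cS$. Each $u$ with $d(u)$ small can be written as
\[
u=e^{\vartheta\cdot T}(\Phi(z)+g),\qquad z\in Z,\quad g\in H^1_c,\quad |z|+\|g\|_{H^1}\sim d(u).
\]
The decomposition with $(z,g)$ small is unique, with $\vartheta_0$ taken modulo $2\pi$, and is continuous in $u$. Along solutions, $(\vartheta,z)$ is $C^1$ in time.
\end{lemma}

\begin{proof}
Apply the implicit function theorem to $P_d(e^{-\vartheta\cdot T}u-\Phi(z))=0$. The left side is smooth in $(\vartheta,z)$ and $u\in H^{-1}$. Its differential in $(\vartheta,z)$ at $(0,0,\phi)$ is the isomorphism $-(\vartheta\cdot T\phi+z)$. The result extends along the orbit by symmetry, since $e^{\vartheta\cdot T}\phi$ is close to $\phi$ only for group elements close to the identity.
\end{proof}

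For a solution, put $U=\Phi(z)+g$, $\gamma_0=\dot\vartheta_0+\omega$ and $\gamma_a=\dot\vartheta_a$ for $a\neq0$. Then
\begin{equation}\label{eqU}
\dot U+\gamma\cdot TU=J\nabla S(U).
\end{equation}
Applying $P_d$, we see that $\gamma$ and $\dot z$ are continuous functions of $(z,g)$, of size $O(|z|+\|g\|_{H^1})$.

Now take $\Phi$ from Lemma \ref{lem:profile} and suppose $|z|+\|g\|_{H^1}\le\epsilon$. Set
\[
\mathcal R=R-D\Phi\,(\dot z-Y)-(\gamma-c)\cdot T\Phi,\qquad \mathfrak e=\epsilon\|g\|_X+|z|^{N+1}.
\]
From \eqref{profile} and \eqref{eqU} we get
\begin{align}
\partial_t\Phi&=J\nabla S(\Phi)-\gamma\cdot T\Phi-F-\mathcal R,\label{eqPhi}\\
\dot g&=\cL g+F+h,\label{eqg1}\\
\dot g&=J\big(-\Delta+\omega+\beta(|g|^2)\big)g-\gamma\cdot Tg+\mathcal E.\label{eqg2}
\end{align}
The last two are the same equation, with
\begin{align*}
h&=J[n(\Phi+g)-n(\Phi)-n'(\phi)g]-\gamma\cdot Tg+\mathcal R,\\
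\mathcal E&=JVg+J[n(\Phi+g)-n(\Phi)-n(g)]+F+\mathcal R .
\end{align*}

\begin{lemma}\label{lem:err}
For small $\epsilon$,
\[
|\dot z-Y|+\|\langle x\rangle^2\mathcal R\|+\|h\|_w\lesssim\mathfrak e,\qquad \|\langle x\rangle^2\mathcal E\|\lesssim\|g\|_w+|F|+\mathfrak e .
\]
\end{lemma}

\begin{proof}
For some integer $l\ge1$, the bracket in $h$ is $O((|z|+|g|+|g|^l)|g|)$. Since $n(0)=0$, the bracket in $\mathcal E$ is $O(|\Phi||g|(1+|g|^l))$. For $k\ge2$, Sobolev's inequality gives
\[
\||g|^k\|_w\le\|\langle x\rangle^{-2}g\|_{L^4}\|g\|_{L^{4k-4}}^{k-1}\lesssim\epsilon\|g\|_X .
\]
As $|\gamma|\lesssim\epsilon$, it follows that $\|h-\mathcal R\|_w\lesssim\epsilon\|g\|_X$. By \eqref{eqg1}, $P_dh=0$. The map $(y,\gamma)\mapsto P_d(D\Phi\,y+\gamma\cdot T\Phi)$ is uniformly invertible for small $z$, so $|\dot z-Y|+|\gamma-c|\lesssim\mathfrak e$. All the bounds follow.
\end{proof}

\section{Proof of Proposition \ref{prop:escape}}\label{sec:escape}

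The decomposition $v=z_0+\sum_{\lambda>0}(z_\lambda+z_{-\lambda})+g$ is orthogonal for $\langle\cH\cdot,\cdot\rangle$. Also $\langle\phi,v\rangle=\langle\cH\eta_0,v\rangle$ depends only on $z_0$. By the choice of $M$ and Lemma \ref{lem:coer}, Taylor's formula gives, for any $\Phi$ as in Lemma \ref{lem:mod} and some $c_0>0$,
\begin{equation}\label{cone}
\cK(\Phi(z)+g)\ge c_0(|z|^2+\|g\|_{H^1}^2)-C\sum_{\lambda\in\Lambda_-}|z_\lambda|^2 .
\end{equation}
If $\Lambda_-=\emptyset$ there is nothing more to prove. Otherwise take $\Phi$ from Lemma \ref{lem:profile}. By \eqref{cone} and Lemma \ref{lem:profile}(3), for small $(z,g)$,
\begin{equation}\label{lower}
\cK(\Phi(z)+g)<0\quad\Longrightarrow\quad z\neq0\ \text{ and }\ |F(z)|\gtrsim|z|^N .
\end{equation}

Let $\mathcal X_\epsilon$ be the set of $(z,g)$ such that the solution with datum $U=\Phi(z)+g$ exists and satisfies $|z(t)|+\|g(t)\|_{H^1}\le\epsilon$ for all $t\in\R$. The NLS induces a flow on $\mathcal X_\epsilon$. Write $\Pi(u)=\Im\int\bar u\nabla u$.

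\begin{lemma}\label{lem:meas}
Suppose that a solution has $\cK(u)<0$ and $d(u(t))\le\epsilon_0$ for $t\ge0$, with $\epsilon_0$ small. Then for some $\epsilon\lesssim\epsilon_0$ there is an invariant Borel probability measure $\mu$ on $\mathcal X_\epsilon$ such that, almost surely, $\cK(U)<0$ and, if $V=0$, $\Pi(U)=0$.
\end{lemma}

\begin{proof}
First, $\cK$ is weakly lower semicontinuous on a small $H^1$ ball around $\phi$. Indeed let $U+w_n$ lie in this ball, with $w_n\rightharpoonup0$. Local compactness gives $Q(U+w_n)=Q(U)+Q(w_n)+o(1)$ and
\begin{align*}
S(U+w_n)&=S(U)+\frac12\int|\nabla w_n|^2+\omega|w_n|^2+B(|w_n|^2)\,dx+o(1)\\
&\ge S(U)+\frac\omega2Q(w_n)+o(1).
\end{align*}
The last term of $\cK$ decreases by at most $2M|Q(U)-Q(\phi)|Q(w_n)+o(1)$. On a small ball this is absorbed by $\frac\omega2Q(w_n)$.

Next consider solutions that stay close to the orbit on a compact time interval, normalized by $\vartheta(0)=0$. They are bounded in $H^1$ and uniformly Lipschitz in $H^{-1}$, and their parameters $(\vartheta,z)$ are uniformly Lipschitz. A subsequence therefore converges, uniformly in time in the weak topology, to a solution, and the parameters converge too. By uniqueness for \eqref{NLS} and in Lemma \ref{lem:mod}, $\mathcal X_\epsilon$ is weakly compact and its flow is weakly continuous.

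The same argument, applied to $u(t_n+\cdot)$ with $t_n\to\infty$, shows that the compact metrizable invariant set $\mathcal X_{C\epsilon_0}\cap\{\cK\le\cK(u)\}$ is not empty. By the Krylov--Bogoliubov theorem it carries an invariant probability measure. The weak and strong topologies have the same Borel sets.

If $V=0$, push this measure forward by the map that sends $U$ to the coordinates $(z,g)$ of $e^{-\im k\cdot x}U$, where $k=\Pi(U)/\|U\|^2$. The vector $k$ is conserved, and it is $O(\epsilon_0)$ because $\Pi(\phi)=0$. By Galilean invariance the map commutes with the flow. It makes $\Pi$ vanish and does not increase $\cK$.
\end{proof}

Let $\E$ denote integration with respect to $\mu$. If a bounded function on $\mathcal X_\epsilon$ has a bounded derivative along the flow, that derivative has expectation zero.

\begin{lemma}\label{lem:vir}
There is $C_1$ such that, for all small $\epsilon$,
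\[
\E\|g\|_X^2\le C_1\,\E\big(\|g\|_w^2+|F|^2+|z|^{2N+2}\big).
\]
\end{lemma}

\begin{proof}
If $V\ne0$ put $y=\mathbf v=0$. If $V=0$ put
\[
y=\|\Phi\|^{-2}\int x|\Phi|^2dx,\qquad \mathbf v=\dot y+(\gamma_1,\gamma_2).
\]
In the second case, differentiating $\int(x-y)|\Phi|^2=0$ with \eqref{eqPhi} gives
\[
\|\Phi\|^2\mathbf v=2\Pi(\Phi)-2\langle(x-y)\Phi,F+\mathcal R\rangle .
\]
Since $\Pi(\Phi+g)=0$, we have $|\Pi(\Phi)|\lesssim\|g\|_w+\epsilon\|\nabla g\|$. So in both cases
\begin{equation}\label{vel}
|\mathbf v|\lesssim\|g\|_w+|F|+\mathfrak e .
\end{equation}

Take $\chi\in C_c^\infty$ equal to $1$ near $0$. Set $\mathbf a=(x-y)\chi((x-y)/L)$ and $I=\Im\int\bar g\,\mathbf a\cdot\nabla g$. Let $G(s)=s\beta(s)-B(s)$. The local momentum law for \eqref{eqg2} gives, with summation over $j,k$,
\begin{align*}
\dot I={}&2\int\partial_j\mathbf a_k\Re(\partial_j\bar g\,\partial_kg)-\frac12\int(\Delta\operatorname{div}\mathbf a)|g|^2+\int(\operatorname{div}\mathbf a)\,G(|g|^2)\\
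&-\mathbf v_j\int\partial_j\mathbf a_k\Im(\bar g\,\partial_kg)+\Im\int\bar{\mathcal E}\,(2\mathbf a\cdot\nabla g+g\operatorname{div}\mathbf a).
\end{align*}
This holds for $g\in C_tH^1$ by mollification. We have $\E\dot I=0$. By Lemma \ref{lem:err} each term is bounded uniformly in $L\ge1$. Letting $L\to\infty$, dominated convergence yields
\[
\E\Big[2\|\nabla g\|^2+2\int G(|g|^2)-\mathbf v\cdot\Pi(g)+2\Im\int\bar{\mathcal E}\,((x-y)\cdot\nabla g+g)\Big]=0 .
\]
In the plane $\int|g|^k\lesssim\|g\|^2\|\nabla g\|^{k-2}$ for $k\ge4$. Since $G(s)=O(s^2)$ at $0$, we get $\int|G(|g|^2)|\lesssim\epsilon^2\|\nabla g\|^2$. Also $|\Pi(g)|\le\epsilon\|\nabla g\|$. By \eqref{vel} and Lemma \ref{lem:err}, the last two terms are $O\big((\|g\|_w+|F|+\mathfrak e)\|g\|_X\big)$. Young's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{lem:koop}
For each $\varsigma>0$ there is $C_\varsigma$, independent of $\epsilon$ and $\mu$, such that
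\[
\E\big(\|g\|_w^2+|F|^2\big)\le2\varsigma\,\E\|\nabla g\|^2+C_\varsigma\,\E\,\mathfrak e^2 .
\]
\end{lemma}

\begin{proof}
The flow acts on $L^2(\mu)$ as a strongly continuous unitary group $e^{\im t\mathsf D}$, and $\im\mathsf D$ is the time derivative. Take $\delta$ from Lemma \ref{lem:lin}. For $\tau\in\mathcal T$ let $\chi_\tau$ be the spectral projection of $\mathsf D$ on $[\tau-\delta,\tau+\delta]$. We may assume that these intervals are disjoint.

Let $\pi(z)$ be a polynomial of frequency $\tau$. By Lemma \ref{lem:err},
\[
\im(\mathsf D-\tau)\pi=\pi_1+O(\mathfrak e),\qquad \pi_1=D\pi\,(Y-Az).
\]
Hence, in the norm of $L^2(\mu)$,
\[
\|(1-\chi_\tau)\pi\|\le\delta^{-1}\big(\|(1-\chi_\tau)\pi_1\|+C\|\mathfrak e\|\big).
\]
By Lemma \ref{lem:profile}(1), $\pi_1$ also has frequency $\tau$, and it vanishes to higher order than $\pi$. After at most $N+1$ iterations we reach a polynomial that is $O(|z|^{N+1})$. Therefore
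\begin{equation}\label{loc}
\E\|(1-\chi_\tau)F^\tau\|^2\lesssim_\delta\E\,\mathfrak e^2 .
\end{equation}

Put $f=\sum_\tau\chi_\tau F^\tau$. Equation \eqref{eqg1} becomes
\[
(\cL-\im\mathsf D)g+f=-(h+F-f)\qquad\text{in }L^2(\mu)\otimes H^{-1}.
\]
By the spectral theorem, a unitary map $L^2(\mu)\to L^2(\Sigma)$ turns $\mathsf D$ into multiplication by a real function $\tau(\sigma)$. Its tensor product with the identity of any Hilbert space is again unitary. After this transformation, for almost every $\sigma\in\Sigma$, we have $g(\sigma)\in H^1_c$ and $f(\sigma)\in E^\delta(\tau(\sigma))$, and the equation holds with $\tau(\sigma)$ in place of $\mathsf D$. Apply Lemma \ref{lem:lin} and integrate in $\sigma$:
\[
\E\big(\|g\|_w^2+\|f\|^2\big)\le\varsigma\,\E\|\nabla g\|^2+C\,\E\|h+F-f\|_w^2 .
\]
Since $\E\|f\|^2=\sum_\tau\E\|\chi_\tau F^\tau\|^2$, the claim follows from \eqref{loc} and Lemma \ref{lem:err}.
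\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop:escape}]
If the proposition fails, Lemma \ref{lem:meas} provides $\mu$ with $\epsilon$ as small as we like. Choose $\varsigma=1/(4C_1)$. Inserting Lemma \ref{lem:vir} in Lemma \ref{lem:koop} gives $\E|F|^2\lesssim\E|z|^{2N+2}$ for small $\epsilon$. By \eqref{lower},
\[
0<\E|z|^{2N}\lesssim\E|F|^2\lesssim\epsilon^2\,\E|z|^{2N},
\]
with constants independent of $\epsilon$. This is absurd for small $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:crit}]
Suppose that $\phi$ is trapped. Then $\cH\ge0$ on $\phi^\perp$, by the last step in the proof of Proposition \ref{prop:notrap}. A null vector $v\perp\phi$ of the form satisfies $\cH v=a\phi$ for some $a\in\R$, and (H3) gives $a=0$. So $\cH$ is coercive on $\{\phi,T_a\phi\}^\perp$. For large $M$ it follows that $\cK(u)\gtrsim d(u)^2$ near the orbit, and $\phi$ is stable. This is the argument of \cite{GSS}.

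Suppose that $\phi$ is not trapped. Then $\cK$ is negative at points arbitrarily close to $\phi$. If $\sigma(\cL)\subset\im\R$, Proposition \ref{prop:escape} gives instability.

Otherwise $\alpha=\max\Re\sigma(A)>0$. Use Lemma \ref{lem:mod} with $\Phi=\phi+z$. Take $u(0)=\phi+\delta z^0$, where $z^0\neq0$ is the real part of an eigenvector of $A$ whose eigenvalue has real part $\alpha$. While $d(u)$ is small, conservation of $S$ and Lemma \ref{lem:coer} give $\|g\|_{H^1}^2\lesssim|z|^2+\delta^2$. Applying $P_d$ to \eqref{eqU} then gives $|\dot z-Az|\lesssim|z|^2+\delta^2$. Since $\|e^{tA}\|\lesssim e^{3\alpha t/2}$, Duhamel's formula and a continuity argument yield
\[
z(t)=\delta e^{tA}z^0+O(\delta^2e^{2\alpha t})
\]
as long as $\delta e^{\alpha t}$ is below a fixed small constant. As $|e^{tA}z^0|\sim e^{\alpha t}$, the distance $d(u(t))$ reaches a size independent of $\delta$.
\end{proof}

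\section{Proof of Proposition \ref{prop:gen}}\label{sec:gen}

Put $\kappa=\sqrt\omega$, $s=s(r)=\psi(r)^2$, $\Delta_n=\partial_r^2+r^{-1}\partial_r-n^2r^{-2}$ and
\[
L_+=-\Delta_m+\omega+V+\beta(s)+2s\beta'(s).
\]
Whenever $L_+$ is invertible, the implicit function theorem gives a locally unique \emph{branch} $\beta\mapsto\psi_\beta$. It is continuous with values in exponentially weighted Sobolev spaces, and smooth along finite dimensional affine families of $\beta$. Condition (H3) implies that $L_+$ is invertible, and it is open along a branch.

In this section a dot denotes the derivative along $\beta+tb$ at $t=0$, where $b\in C_c^\infty(0,\infty)$. For example $\dot\psi=-L_+^{-1}(b(s)\psi)$.

\emph{Sector} $j\in\mathbb Z$ consists of the vectors $e^{-\im j\theta}(e^{-\im m\theta}p(r),e^{\im m\theta}q(r))$, which we identify with $\xi=(p,q)$. There the eigenvalue equation is the real system $\cH_j\xi=\tau\sigma_3\xi$, where
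\begin{equation}\label{ode}
\cH_j=\begin{pmatrix}-\Delta_{m+j}&0\\0&-\Delta_{m-j}\end{pmatrix}+\omega+V+\beta(s)+s\beta'(s)\begin{pmatrix}1&1\\1&1\end{pmatrix}.
\end{equation}
A solution is \emph{regular} if it defines a smooth function on the plane. Regular solutions form a two dimensional space. The Wronskian $W(\xi,\tilde\xi)=r(\xi\cdot\tilde\xi'-\xi'\cdot\tilde\xi)$ is constant on pairs of solutions and vanishes on regular pairs.

Let $\ord f$ be the infimum of the $a\in\R$ such that $f$ and each of its derivatives are $O(e^{ar})$ as $r\to\infty$. Our equations are exponentially small perturbations of Bessel equations. Variation of constants gives two standard facts, valid for the system and for scalar equations of the same type.
\begin{itemize}
\item A nonzero solution is a nonzero solution of the decoupled Bessel equations plus a term of strictly smaller order.
\item The equation with source $f$ has a solution of order at most $\ord f$.
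\end{itemize}
The asymptotic formulas below come from Bessel expansions and may be differentiated. For instance $\psi\sim cr^{-1/2}e^{-\kappa r}$ with $c\ne0$, and $s/s'\to-1/(2\kappa)$.

For $\tau>0$ set $\kappa_\pm=\sqrt{\omega\pm\tau}$. The \emph{fast solution} $\bff=(0,K_{m-j}(\kappa_+r))+\cdots$ is obtained from a Volterra equation at infinity. It depends smoothly on the parameters, also across $\tau=\omega$. A solution $\xi$ has order less than $\kappa_+$ exactly when $W(\bff,\xi)=0$.

All our first variations have the form
\begin{equation}\label{func}
\ell(b)=\sum_{l=0}^{l_0}\int_0^\infty b^{(l)}(s(r))f_l(r)\,dr,\qquad f_l\in C^\infty([0,\infty)).
\end{equation}
We call $\rho=\sum_l(-\partial_r\circ\frac1{s'})^lf_l$ the \emph{density} of $\ell$. If $\ord(s^{-l}f_l)\le a$ for all $l$, then $\ord\rho\le a$.

\begin{lemma}\label{lem:tail}
Suppose that $\ell=0$. Then for large $r$ we have $\rho/s'=\Theta(s^{1/(2m)})$, where $t^k\Theta(t)$ is smooth up to $t=0$ for some integer $k$. In particular, either $\rho=O(e^{-ar})$ for every $a$, or
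\begin{equation}\label{allowed}
\rho\sim c\,(r^{-1/2}e^{-\kappa r})^\nu\quad\text{for some }c\ne0,\ \nu\in\R .
\end{equation}
\end{lemma}

\begin{proof}
The profile $\psi$ has a zero of order $m$ at $r=0$ and finitely many other zeros, all simple. For small $s_0$, the set $\{0<s<s_0\}$ consists of a half line and of one sided neighborhoods of these zeros. On each piece $s$ is a diffeomorphism onto $(0,s_0)$.

For $b$ supported in $(0,s_0)$, integration by parts gives $\ell(b)=\int b(s)\rho\,dr$. So for each value of $s$ in $(0,s_0)$, the sum of $\rho/|s'|$ over the pieces vanishes. Near a zero $r_i$, the function $\rho/|s'|$ is a smooth function divided by a power of $r-r_i$. Moreover $r-r_i$ is a smooth function of $s^{1/(2m)}$ vanishing to finite order. This proves the first claim. The second follows by taking the first nonzero Taylor coefficient of $t^k\Theta$, if there is one.
\end{proof}

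In particular,
\begin{equation}\label{test}
\ell\neq0\quad\text{if}\quad 0<\limsup_{r\to\infty}e^{-ar}|\rho(r)|<\infty\ \text{ for some }a\ne0 .
\end{equation}

Let $\xi,\tilde\xi$ be real regular solutions with $\ord\xi+\ord\tilde\xi\le0$, and set $\ell_{\xi,\tilde\xi}(b)=\int\tilde\xi\cdot\dot\cH_j\xi\,r\,dr$. By \eqref{ode} and the formula for $\dot\psi$, this functional has the form \eqref{func}, with density
\begin{equation}\label{dens}
\rho=r(p\tilde p+q\tilde q-\psi h)-\Big(\frac{rs}{s'}(p+q)(\tilde p+\tilde q)\Big)' .
\end{equation}
Here
\[
h=L_+^{-1}\Big(2\psi\big[\beta'(s)(p\tilde p+q\tilde q)+(\beta'(s)+s\beta''(s))(p+q)(\tilde p+\tilde q)\big]\Big).
\]
Thus $h=Ch_0+h_1$, where $C\in\R$, $h_0/\psi-1$ has negative order, and $\ord h_1\le-\kappa+\ord\xi+\ord\tilde\xi$.

\begin{lemma}\label{lem:nonzero}
\begin{itemize}
\item[(1)] Let $0<\tau\le\omega$, and let $\xi$ be regular, bounded and not a multiple of $\bff$. Then $\ell_{\xi,\xi}\ne0$. If $\tau<\omega$, its density is asymptotic to $ce^{-2\kappa_-r}$ with $c\neq0$.
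\item[(2)] Let $\tau>0$ and let $\bff$ be regular. Then $\ell_{\bff,\tilde\xi}\ne0$ for every regular $\tilde\xi\ne0$.
\end{itemize}
\end{lemma}

\begin{proof}
Below, $c$ denotes nonzero constants.

(1) If $\tau<\omega$, then $rp^2\sim ce^{-2\kappa_-r}$, and \eqref{dens} gives $\rho\sim(1-\kappa_-/\kappa)rp^2$. We conclude by \eqref{test}. If $\tau=\omega$, then $\rho\sim cr^{1-2|m+j|}$, which is not of the form \eqref{allowed}.

(2) The term $Ch_0$ contributes $C(c+o(1))e^{-2\kappa r}$ to $\rho$. Let $\rho_0$ be the rest. If $\tilde\xi=\bff$, then $\rho_0\sim c(1-\kappa_+/\kappa)e^{-2\kappa_+r}$, and \eqref{test} applies whether or not $C=0$.

Let $\tilde\xi$ be independent of $\bff$. Since $W(\bff,\tilde\xi)=0$, the leading part of $\tilde\xi$ is $(p^0,0)$, where $p^0\neq0$ and $(-\Delta_{m+j}+\omega-\tau)p^0=0$. The leading part of $\rho_0$ is then $(2\kappa)^{-1}(rK_{m-j}(\kappa_+r)p^0)'$.
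\begin{itemize}
\item If $\tau<\omega$, then $\rho\sim ce^{(-\kappa_+\pm\kappa_-)r}$, because $\kappa_++\kappa_-<2\kappa$. Use \eqref{test}.
\item If $\tau=\omega$, then $\rho$ is asymptotic to $cr^{1/2\pm|m+j|}e^{-\sqrt2\kappa r}$ or to $cr^{1/2}(\log r)e^{-\sqrt2\kappa r}$. Neither is of the form \eqref{allowed}.
\item If $\tau>\omega$, then $\rho_0=e^{-\kappa_+r}(c\cos(\sqrt{\tau-\omega}\,r+\theta_0)+o(1))$. This oscillation cannot cancel the contribution of $Ch_0$, so \eqref{test} applies with $a=-\kappa_+$ or $a=-2\kappa$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gen}]
Let $\xi\in\cS$ solve $\cH\xi=\tau\sigma_3\xi$ with $\tau$ real. Pairing with $(x\cdot\nabla+1)\xi$ gives
\begin{equation}\label{poh}
\|\nabla\xi\|\lesssim\|\xi\|_w ,
\end{equation}
uniformly for $\beta\in\cU$. So eigenfunctions normalized in $L^2_w$ form a precompact subset of $L^2_w$. As in Lemma \ref{lem:lin}, this bounds $\tau$. In sector $j$ we have $\|\nabla\xi\|\ge(|j|-m)\|\xi\|_w$, which bounds $j$. By (H3), the algebraic multiplicity of the isolated eigenvalue $0$ is constant. Hence, for $\cU$ small, all the positive $\tau$ in question lie in a fixed compact interval $I\subset(0,\infty)$ and belong to a fixed finite set of sectors.

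In each of the following steps we pass to an open dense subset of the set obtained before.

\medskip\noindent\emph{Step 1: $\bff$ is not regular, for any $j$ and any $\tau>0$.}
Let $\br_1,\br_2$ be a basis of regular solutions, smooth in the parameters. Then $\bff$ is regular exactly when $\mathbf w=(W(\bff,\br_1),W(\bff,\br_2))$ vanishes. The condition $\mathbf w\ne0$ on $I$ is open. At a zero of $\mathbf w$, Green's formula gives
\[
W(\dot\bff,\br_i)|_{r=1}=\int_1^\infty\br_i\cdot\dot\cH_j\bff\,r\,dr,\qquad
W(\bff,\dot\br_i)|_{r=1}=\int_0^1\br_i\cdot\dot\cH_j\bff\,r\,dr .
\]
Thus $\dot{\mathbf w}_i=\ell_{\bff,\br_i}(b)$, and $b\mapsto\dot{\mathbf w}$ is onto $\R^2$ by Lemma \ref{lem:nonzero}(2). By compactness there is a family $\beta+\sum_{i\le l}t_ib_i$ such that $\partial_t\mathbf w$ is onto at every zero with $\tau\in I$ and $t$ small. These zeros lie on a manifold of dimension $l-1$, whose projection to $t\in\R^l$ has measure zero. This proves density.

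An eigenfunction with $\tau>\omega$ in a sector would be a multiple of $\bff$. So there are no such eigenvalues.

\medskip\noindent\emph{Step 2: (H4).}
The form $((\cH-\omega\sigma_3)\cdot,\cdot)$ on $X\times H^1$ is coercive up to a compact term. Its kernel is the space of bounded solutions at $\tau=\omega$. Indeed one inclusion is Lemma \ref{lem:reg}. Conversely, a bounded solution has its second component in $\cS$, and its first is a constant plus the Newtonian potential of a Schwartz function of mean zero.

The dimension of the kernel is upper semicontinuous in $\beta$, hence locally constant on an open dense set. There the derivative of the form vanishes on the kernel. If the kernel were nontrivial, it would contain a real $\xi\neq0$ in one sector with $\ell_{\xi,\xi}=0$. This contradicts Step 1 and Lemma \ref{lem:nonzero}(1). The case $\tau=-\omega$ follows by conjugation.

By \eqref{poh} and Lemma \ref{lem:reg}, the positive elements of $\Lambda$ now stay in a compact subset of $(0,\omega)$, locally uniformly in $\beta$. In particular $\Lambda$ is finite.

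\medskip\noindent\emph{Step 3: (H5).}
By Step 1, for $0<\tau<\omega$ the kernel of $\cH_j-\tau\sigma_3$ has dimension at most one. If it is spanned by a unit vector $\xi$, the nearby eigenvalue $e(\tau,\beta)$ of this self-adjoint operator satisfies $\partial_\tau e=-(\sigma_3\xi,\xi)$. Also $\dot e$ is a nonzero multiple of $\ell_{\xi,\xi}(b)$, which is nonzero for suitable $b$. Apply Sard's theorem to the projection of $\{e=0\}$ onto a finite dimensional family of $\beta$. For a dense set of $\beta$ we get $(\sigma_3\xi,\xi)\ne0$ at every zero of $e$, and this condition is open.

Each positive $\lambda\in\Lambda$ is then algebraically simple in each sector where it occurs, and continues smoothly with $\beta$. The generalized eigenvectors of the eigenvalues with positive real part span a space on which $(\cH\cdot,\cdot)$ vanishes, so this space has finite dimension. The same holds for negative real part. Thus $L^2_d$ is the finite dimensional range of the Riesz projection of a symmetric spectral set. This projection is $\Omega$-symmetric, so $\Omega$ is nondegenerate on $L^2_d$.

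\medskip\noindent\emph{Step 4: nonresonance.}
On an open dense set, any two eigenvalue branches are locally either identical or everywhere different. Let $\lambda_1<\dots<\lambda_n$ be the distinct ones. By Lemma \ref{lem:nonzero}(1), the density of $b\mapsto\dot\lambda_i$ is asymptotic to $c_ie^{-2\sqrt{\omega-\lambda_i}\,r}$ with $c_i\ne0$. By \eqref{test} these functionals are linearly independent. So any finite list of nontrivial relations $\sum k_i\lambda_i\in\{0,\omega\}$, with $k\in\mathbb Z^n$, fails on an open dense set.

We thus obtain (H6a) for every positive $\lambda\in\Lambda$, with $N=N_\lambda$ defined by $(N-1)\lambda<\omega<N\lambda$. Put
\[
\mu_k=\kappa-\sqrt{\omega-k\lambda}>0,\qquad 1\le k<N .
\]
These are linearly independent analytic functions of $\lambda$, since their Taylor coefficients at $0$ give a Vandermonde matrix. So we may also assume that the sums $\mu_{k_1}+\dots+\mu_{k_n}$ are different for different partitions $N=k_1+\dots+k_n$ into parts smaller than $N$.

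\medskip\noindent\emph{Step 5: the Fermi golden rule.}
Let $\xi_1$ be a real eigenvector for $\lambda$ in sector $j$. For $2\le k<N$, equation \eqref{harm} has a unique solution $\xi_k=(p_k,q_k)\in\cS$. It is real and lies in sector $kj$.

In sector $Nj$, at $\tau=N\lambda$, let $\br=W(\bff,\br_2)\br_1-W(\bff,\br_1)\br_2$. By Step 1 this is a nonzero regular solution independent of $\bff$, and $W(\bff,\br)=0$. It is therefore bounded, locally uniformly in $\beta$. Its second component has negative order, and its first is
\[
r^{-1/2}\big(c\cos(k_*r+\theta_0)+O(1/r)\big),\qquad c\ne0,\quad k_*=\sqrt{N\lambda-\omega}.
\]
The function
\[
\Gamma(\beta)=\int_0^\infty\br\cdot G_N(\xi_1,\dots,\xi_{N-1})\,r\,dr
\]
is continuous. If $\Gamma\neq0$, integration by parts shows that $\xi_1$ radiates by order $N$. We claim that $b\mapsto\dot\Gamma$ is nonzero at every zero of $\Gamma$. It then follows that $\Gamma\ne0$ on an open dense set.

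Suppose $\Gamma=0$. We first solve \eqref{harm} for $k=N$. Take one particular solution regular at $0$ and one of negative order. Their difference has Wronskian $\pm\Gamma=0$ with $\br$. The homogeneous solutions with this property form a three dimensional space, spanned by $\br_1,\br_2,\bff$. Hence there is a regular solution $\xi_N$ of negative order.

Next we determine the tails. Put $\xi_0=(\psi,\psi)$ and
\[
\mathbf U=\sum_{k=0}^N\zeta^k\xi_k=\psi\,(1+\sP,\,1+\sQ),\qquad \sP=\sum_{k\ge1}\zeta^k\sP_k,\quad\sQ=\sum_{k\ge1}\zeta^k\sQ_k .
\]
The nonlinearity is $\beta(\mathbf U_1\mathbf U_2)\mathbf U$, expanded formally in $\zeta$. Every term of $G_k$ has at least three factors among the $p_l,q_l$ with $0\le l<k$, and at least one of them is a $q_l$. By induction, $p_k$ and $q_k$ solve scalar equations with sources of order less than $-\kappa$. It follows that all the $\sQ_k$, and $\sP_N$, have negative order. For $k<N$, either $\sP_k$ has negative order, or $\sP_k\sim c_ke^{\mu_kr}$ with $c_k\ne0$. In the second case we call $k$ \emph{slow}. By Step 1, $k=1$ is slow.

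Among the partitions of $N$ into slow parts, let $k_1+\dots+k_n$ be the one that maximizes $\sum\mu_{k_i}$. It is unique by Step 4. Call the maximum $\mu_*$. Any monomial in the $\sP_k,\sQ_k$ of total index at most $N$, other than $\sP_{k_1}\cdots\sP_{k_n}$, has order less than $\mu_*$. To see this, delete its factors of negative order and complete it with factors $\sP_1$.

Now we differentiate. Keeping $\xi_N$ fixed, for all nearby $\beta$ we have
\[
\Gamma=\int\br\cdot[(\cH_{Nj}-N\lambda\sigma_3)\xi_N+G_N]\,r\,dr .
\]
The bracket vanishes at the base point, so $\br$ need not be differentiated. Let $\mathbf n_k[b]$ be the coefficient of $\zeta^k$ in $b(\mathbf U_1\mathbf U_2)\mathbf U$. The derivative of the bracket is
\[
\mathbf n_N[b]-N\dot\lambda\sigma_3\xi_N+\sum_{l<N}M_{N-l}\dot\xi_l ,
\]
where the $M_l$ are exponentially decreasing matrices independent of $b$. Likewise
\[
(\cH_{kj}-k\lambda\sigma_3)\dot\xi_k=k\dot\lambda\sigma_3\xi_k-\mathbf n_k[b]-\sum_{l<k}M_{k-l}\dot\xi_l,\qquad1\le k<N .
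\]
Starting from $\dot\psi$, and normalizing by $\dot\xi_1\perp\xi_1$, these equations determine $\dot\lambda$ and the $\dot\xi_k$ linearly from $\mathbf n_0[b],\dots,\mathbf n_{N-1}[b]$. The inverses and the reduced inverse involved are self-adjoint and preserve $\cS$. Transposing them, we find Schwartz profiles $\mathbf y_k$, independent of $b$, with
\[
\dot\Gamma=\int\br\cdot\mathbf n_N[b]\,r\,dr+\sum_{k<N}\int\mathbf y_k\cdot\mathbf n_k[b]\,r\,dr .
\]

This has the form \eqref{func}, because
\[
b(\mathbf U_1\mathbf U_2)=\sum_l\frac{s^lb^{(l)}(s)}{l!}(\sP+\sQ+\sP\sQ)^l .
\]
All terms contribute densities of order less than $\mu_*-\kappa$, except those containing both $\sP_{k_1}\cdots\sP_{k_n}$ and the first component of $\br$. With $\tilde b(s)=sb(s)$, the part of $b(s(1+\sP))(1+\sP)$ of degree $n$ in $\sP$ is $s^{n-1}\tilde b^{(n)}(s)\sP^n/n!$. So the exceptional terms add up to $\int\tilde b^{(n)}(s)s^{n-1}f\,dr$, where
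\[
f=\Re\big(c'e^{ar}(1+O(1/r))\big),\qquad a=\mu_*-\kappa+\im k_*,\quad c'\in\C\setminus\{0\}.
\]
Their density is $s(-\partial_r\circ\frac1{s'})^n(s^{n-1}f)$. Hence the density of $\dot\Gamma$ is
\[
\rho=\Re\Big(c'e^{ar}\prod_{i=1}^n\frac{a-2\kappa(n-1-i)}{2\kappa}\Big)+o\big(e^{(\mu_*-\kappa)r}\big).
\]
No factor vanishes, since $a\notin\R$. So $\rho$ changes sign infinitely often and does not decay faster than every exponential. Lemma \ref{lem:tail} proves the claim.

We may therefore assume that $\Gamma\ne0$ for each of the finitely many sector eigenvectors. A general nonzero $\xi\in\ker(\cL-\im\lambda)$ is a combination of these. Let $j$ be the largest sector present in $\xi$, with component $\alpha\xi_1$, $\alpha\neq0$. By induction on $k$, the component of the corresponding $G_N$ in sector $Nj$ is $\alpha^NG_N(\xi_1,\dots,\xi_{N-1})$. So $\xi$ also radiates by order $N$. This is (H6b).
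\end{proof}

\section{Theorem \ref{th:main} and spectrally stable vortices}\label{sec:appl}

Without a potential, nondegeneracy is generic too. The following lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:nondeg}
Let $V=0$. On any branch along which $L_+$ is invertible, (H3) holds for an open dense set of $\beta$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:main}]
Call a vortex \emph{good} if $L_+$ is invertible and (H3)--(H6) hold along its branch in a neighborhood of $\beta$. Good vortices are unstable, by Theorem \ref{th:crit} and Proposition \ref{prop:notrap}. By Lemma \ref{lem:nondeg} and Proposition \ref{prop:gen}, they form an open dense subset of every branch.

Fix $\omega$, $m$ and $n\in\mathbb N$. Let $\mathcal P(\beta)$ be the set of profiles with $\|\psi\|_{L^\infty}\ge1/n$ and $|\psi|\le ne^{-\kappa r/2}$. Every profile belongs to such a set for some $n$. By elliptic estimates, if $\beta_k\to\beta$ and $\psi_k\in\mathcal P(\beta_k)$, then a subsequence of the vortices converges in $H^2$ to a vortex with profile in $\mathcal P(\beta)$. Hence the set $\mathcal G_{\omega,m,n}$ of the $\beta$ for which all of $\mathcal P(\beta)$ is good is open.

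We show that it is dense. If $L_+$ is not invertible at $\psi\in\mathcal P(\beta)$, its kernel is spanned by one function $h\sim cK_m(\kappa r)$. The functional $\int b(s)\psi h\,r\,dr$ has density asymptotic to $c'e^{-2\kappa r}$ with $c'\neq0$, so it is nonzero by \eqref{test}. By compactness there are $b_1,\dots,b_l$ such that
\[
(t,\psi)\mapsto-\Delta_m\psi+\omega\psi+\Big(\beta+\sum t_ib_i\Big)(\psi^2)\psi
\]
is a submersion near $\{0\}\times\mathcal P(\beta)$. There its zero set is a manifold of dimension $l$. Apply Sard's theorem to the projection onto $t$. We find $\beta_1$ arbitrarily close to $\beta$ such that $L_+$ is invertible on all of $\mathcal P(\beta_1)$. This set is then finite, and for $\beta_2$ near $\beta_1$ the set $\mathcal P(\beta_2)$ lies on the corresponding finitely many branches. Each of them is good on an open dense set, which proves density.

Intersect the sets $\mathcal G_{\omega,m,n}$ over all $m,n$ and all $\omega\in\mathbb Q_{>0}\cup\{\omega_0\}$. This gives a residual set on which (1) holds. For (2), let $\omega_1\in\mathcal O$ be rational, so that $\phi_{\omega_1}$ is good. The function $\phi_\omega(\sqrt{\omega_1/\omega}\,x)$ is a vortex of frequency $\omega_1$ for the nonlinearity $(\omega_1/\omega)\beta$. For $\omega$ near $\omega_1$ it lies on the branch of $\phi_{\omega_1}$, so it is unstable. Instability is preserved by this scaling.
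\end{proof}

For \eqref{CQ}, spectral stability rests on the computations of \cite{PW}. The next example needs no numerical input.

\begin{proposition}
There are a radial $V$ and a nonempty open set of $\beta\in\cB$ for which \eqref{NLS} has a vortex that is spectrally stable and orbitally unstable.
\end{proposition}

\begin{proof}
Let $V=-De^{-r^2}$ with $D$ large, and let $e_n$ be the lowest eigenvalue of $-\Delta_n+V$. By the harmonic approximation, the low eigenvalues of this operator are $-D+(2|n|+2+4k)\sqrt D+o(\sqrt D)$, with $k\ge0$. So $2e_1<e_0$, and $e_0$ is the only eigenvalue of $-\Delta_0+V$ in $(-\infty,e_1]$. If $e_2-e_1=e_1-e_0$, we destroy this equality by a small change of $V$ near the origin, where only the eigenfunction of $e_0$ does not vanish.

Take $\beta_0(s)=s$ and a small vortex with $m=1$ and $\psi>0$ bifurcating from $e_1$, so that $\omega$ is close to $-e_1$. Then $-\Delta_1+\omega+V+s\ge0$, with kernel spanned by $\psi$. By \eqref{ode}, $L_+>0$, $\cH_0\ge0$ with one dimensional kernel, and $\cH_j>0$ for $|j|\ge2$.

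By perturbation from $\psi=0$, each of $\cH_{\pm1}$ is invertible and has one negative eigenvalue. In the same way $\sigma_3\cH_1$ has a simple, hence real, eigenvalue near $e_1-e_0\in(0,\omega)$, whose eigenvector $\xi$ has $(\cH\xi,\xi)<0$. So (H3) holds, $\cH$ has negative index two, and $\cH$ is negative definite on the invariant plane spanned by $\xi$ and its conjugate. These properties persist for $\beta$ near $\beta_0$.

The form $(\cH\cdot,\cdot)$ is nonnegative on the $\cH$-orthogonal complement of that plane. An eigenvector of $\cL$ with eigenvalue outside $\im\R$ would be a null vector in this complement, hence an element of $\ker\cH$, which is impossible. So $\phi_\beta$ is spectrally stable. The plane is orthogonal to $\phi_\beta$, so $\phi_\beta$ is not trapped. Theorem \ref{th:iff} concludes the proof.
\end{proof}

\appendix

\section{Appendix: proof of Lemma \ref{lem:nondeg}}\label{app}

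\emph{The slope.} The set where $\langle L_+^{-1}\psi,\psi\rangle=0$ is closed. Suppose it has an interior point. By the scaling used in Section \ref{sec:appl}, $\partial_\omega Q(\phi_{\omega,\beta})=0$ on an open set of pairs $(\omega,\beta)$. The action $(E+\omega Q)(\phi_{\omega,\beta})$ has $\omega$-derivative $Q$, so it is affine in $\omega$ there. The same is then true of its derivative in the direction $b$, which is
\[
\frac12\int_0^\infty b(\sigma)\,\big|\{|\phi_{\omega,\beta}|^2>\sigma\}\big|\,d\sigma .
\]
So for three equally spaced frequencies, the second difference of the area $|\{|\phi_{\omega,\beta}|^2>\sigma\}|$ vanishes for almost every $\sigma$. But this area is asymptotic to $\pi(\log\sigma)^2/(4\omega)$ as $\sigma\to0$, and $1/\omega$ is strictly convex. This is a contradiction.

\medskip\noindent\emph{The kernel.} Scale so that $\omega=1$. On an open dense set $\dim\ker\cH$ is locally constant. There $\ell_{\xi,\xi}=0$ for every real $\xi\in\ker\cH_j$. In sector $0$ the kernel is spanned by $T_0\phi$, since $L_+$ is invertible. Sector $-j$ is conjugate to sector $j$, so let $j\ge1$.

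Up to terms of negative order, $p/\psi$, $q/\psi$, $h/\psi$ and $-\psi'/\psi$ are equal to
\[
\sP=a_+\frac{K_{m+j}}{K_m},\qquad \sQ=a_-\frac{K_{m-j}}{K_m},\qquad C,\qquad \mathsf k=-\frac{K_m'}{K_m},
\]
and $\xi=0$ if $a_+=a_-=0$. For $j=1$ the translation mode $(\psi'-m\psi/r,\psi'+m\psi/r)$ has $a_+\ne0$. Subtracting a multiple of it, we may assume $a_+=0$ in that sector. We must show that $\xi=0$.

By \eqref{dens}, up to a term of negative order,
\[
\rho/s=-r(2\sP\sQ+C)+\Big(\frac{r(\sP+\sQ)^2}{2\mathsf k}\Big)' .
\]
In particular $\rho/s'=O(r)=O(|\log s|)$. By Lemma \ref{lem:tail}, $\rho/s'$ then converges exponentially to a constant. So for some $c\in\R$ the function
\[
\Xi(r)=-r(2\sP\sQ+C)+\Big(\frac{r(\sP+\sQ)^2}{2\mathsf k}\Big)'-c\,\mathsf k
\]
decays exponentially as $r\to+\infty$.

The asymptotic expansions of $K_n$ hold for $|\arg r|\le3\pi/4$. Hence, for large $r_0$, the function $w\mapsto(1+w)^{-2}\Xi(r_0+w^{3/2})$ is holomorphic and bounded in $\Re w>0$. It decays faster than every exponential on the positive axis, so it vanishes by the Phragm\'en--Lindel\"of principle. By analyticity $\Xi=0$ on $(0,\infty)$.

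Let $j\ge2$ and $a_+\ne0$. As $r\to0$ we have $\sP\sim a'r^{-j}$ with $a'\ne0$, $\sQ=O(r^{2-j}|\log r|)$ and $\mathsf k\sim m/r$. This gives $\Xi\sim a'^2(1-j)m^{-1}r^{1-2j}$, a contradiction. Therefore $a_+=0$ in every case.

Finally let $r\to\infty$. Then $\mathsf k=1+\frac1{2r}+O(r^{-2})$ and $(r\sQ^2/2\mathsf k)'=a_-^2/2+O(r^{-2})$, so
\[
0=\Xi=-Cr+\Big(\frac{a_-^2}2-c\Big)-\frac c{2r}+O(r^{-2}).
\]
Hence $c=0$ and $a_-=0$. Thus $\xi=0$, and $\ker\cH=\Span\{T_a\phi\}$.\qed

\end{document}
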